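# Convergence of the High-Order Spectral Method for Water Waves: A Shifted Boundary Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** The high-order spectral (HOS) method has been a standard solver for nonlinear water waves since 1987. It shifts the boundary condition from the free surface to the rest level by a Taylor expansion of order $M$, and it retains the Fourier modes up to wavenumber $K$. The truncated equations are believed to be ill-posed, and for smooth non-analytic waves only regularized quadratic truncations have been justified. We prove convergence at every order, in any dimension, at finite or infinite depth. First, the unmodified method has the expected accuracy for waves of small steepness $\varepsilon$, on times of order $1/\varepsilon$, for $K$ in a range of negative powers of $\varepsilon$. Second, after a linear, Hamiltonian modification of the highest wavenumbers, the method converges faster than any power of $1/K$ for fixed waves, with $M=O(\log K)$ for each power. In deep water this covers all slopes below $45^\circ$. Finally, scalar weights on the Taylor terms extend convergence to every smooth solution whose surface is a graph.

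## 1. Introduction

This article gives a stability and convergence analysis of the HOS method of arbitrary order for the periodic gravity water wave problem.

The method goes back to Dommermuth and Yue [12] and West et al. [25]. Craig and Sulem [11] formulated it through the Taylor series of the Dirichlet-to-Neumann operator; see [21] for a comparison of the versions. It needs no mesh of the moving domain and is evaluated by fast Fourier transforms, which explains its wide use in ocean engineering [14].

The theory has remained incomplete. For a *given* surface, convergence and analytic continuation of the series are well understood [10, 19, 20]. For the *evolution*, Ambrose, Bona and Nicholls [2] gave evidence that the quadratic and cubic truncations are ill-posed in Sobolev spaces. The closest earlier result is that of Duchêne and Melinand [13]. They regularized the quadratic truncation without losing its Hamiltonian structure, justified it for small steepness, and left the extension to arbitrary order open. A different hierarchy of expansions is justified for analytic data in [9], and boundary integral methods have their own convergence theory [5, 16]. We know of no convergence theorem for the HOS method with $M\ge3$, or at fixed steepness, for non-analytic solutions.

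Our starting point is the analysis of the shifted boundary method by Atallah, Canuto and Scovazzi [3], which builds on [18] and has a precursor in [6]. That method moves a Dirichlet condition to a surrogate boundary by a Taylor expansion. The observation of [3] is that the resulting extra terms need not have a sign. If the shift $\boldsymbol d$ is small relative to the mesh size $h$, namely $|\boldsymbol d|\lesssim h^{1+\zeta}$ with $\zeta>0$, inverse inequalities absorb them, and the Taylor remainder becomes a consistency error.

The HOS method is a shifted boundary method with a flat surrogate boundary and $h=1/K$. We therefore never ask the truncated equations to be well-posed. We take the energy from the exact problem and absorb the Taylor tail by inverse inequalities. This gives three results.

1. The unmodified method is accurate to relative order $\varepsilon^M(1+t)$ for $t\lesssim1/\varepsilon$. The Fourier cutoff is harmless under the gap condition $\varepsilon\le h^{3/2}$ (Theorem 2 and Corollary 2).
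2. A *spectral capillarity* term removes the gap condition, and the method then converges at fixed steepness (Theorem 2 and Corollary 1).
3. A weighted version converges with no restriction on the slope (Theorem 3).

Several other ingredients are borrowed. The flattening argument follows Nicholls and Reitich [19]. The good unknown and the basic linearized energy are those of Lannes [17]. Spectral capillarity is a conservative analogue of Tadmor's spectral viscosity [23]. The passage from linear stability to nonlinear convergence is Strang's [22], and resummation by conformal maps is taken from Bruno and Reitich [7]. The main new tool is the energy (17), which is compatible with both the Fourier cutoff and the good unknown.

Section 2 describes the shift. Section 3 proves stability and convergence, Section 4 treats arbitrary slopes, and Section 5 states the limits of the results.

## 2. The HOS method as a shifted boundary method

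*Notation.* We work on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge1$, with a fixed depth $H\in(0,\infty]$. We write $(u,v)=\int uv$, $\|\cdot\|$ for the $L^2$ norm, and $\|u\|_s=\||D|^su\|$ with the zero mode omitted. Elevations have zero mean and potentials are taken modulo constants. We set
$$|\zeta|_*=\operatorname*{ess\,sup}\big(|\nabla\zeta|^2+|\zeta|^2/H^2\big)^{1/2},\qquad \|(\zeta,\psi)\|_*=|\zeta|_*+\|\psi\|_{1/2}.$$
The space $\mathcal P_K$ consists of the real trigonometric polynomials with modes $0<|k|\le K$. Its $L^2$ projection is $\Pi$, and $\Pi^\perp=I-\Pi$. Constants in $\lesssim$ never depend on $K$, $M$, $\varepsilon$ or $t$.

### 2.1. The true domain, the surrogate domain and a flattening map

The true domain is $\{-H<y<\zeta(x)\}$ and the surrogate domain is $\{-H<y<0\}$. Let $\Phi$ be harmonic in the true domain, with finite energy, trace $\psi$ on the surface, and no flux through the bottom. The Dirichlet-to-Neumann operator is
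$$G[\zeta]\psi=(\partial_y\Phi-\nabla\zeta\cdot\nabla\Phi)|_{y=\zeta}=-\nabla\cdot\int_{-H}^{\zeta}\nabla\Phi\,dy. \tag{1}$$
The map $y\mapsto y+(1+y/H)\zeta(x)$ sends the surrogate domain onto the true one. It turns the Dirichlet integral into $\int\nabla_{x,y}u\cdot A_\zeta\nabla_{x,y}u$, where
$$A_\zeta=\begin{pmatrix}JI&-p\\-p^T&(1+p\cdot p)/J\end{pmatrix},\qquad J=1+\zeta/H,\quad p=(1+y/H)\nabla\zeta.$$
Hence
$$(\psi',G[\zeta]\psi)=\int\nabla_{x,y}u'\cdot A_\zeta\nabla_{x,y}u, \tag{2}$$
where $u$ is the transformed potential and $u'$ is any finite-energy extension of $\psi'$.

We call a complex Lipschitz function $\zeta$ *admissible* if $\operatorname{Re}A_\zeta\ge cI$ and $|A_\zeta|\le1/c$ for some $c>0$. This property is stable under perturbations that are small in $|\cdot|_*$. Every real $\zeta$ with $\min(H+\zeta)>0$ has it.

**Lemma 1 (Holomorphic extension).**

(i) If $|\zeta|_*\le\rho<1$, then $\zeta$ is admissible with $c=c(\rho)$.

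(ii) On admissible $\zeta$, the operator $G[\zeta]$ is holomorphic in $\zeta$ and $\|G[\zeta]\psi\|_{-1/2}\lesssim\|\psi\|_{1/2}$. For real $\zeta$ it is symmetric and $(\psi,G[\zeta]\psi)\simeq\|\psi\|_{1/2}^2$.

(iii) If $\zeta$ is also smooth, then $\|G[\zeta]\psi\|_{s-1}\lesssim\|\psi\|_s$ for $s\ge1/2$. The constant depends on $c$, $s$ and finitely many derivatives of $\zeta$.

*Proof.* (i) Write $J=|J|e^{i\theta}$. Then $\operatorname{Re}J\ge1-\rho$ and $|\sin\theta|\le|\zeta|/H$. The Schur complement of the first block of $\operatorname{Re}A_\zeta$ is
$$\operatorname{Re}\frac{1+p\cdot p}{J}-\frac{|\operatorname{Re}p|^2}{\operatorname{Re}J}=\frac{\cos^2\theta-|\operatorname{Im}(e^{-i\theta}p)|^2}{\operatorname{Re}J}\ge\frac{1-\rho^2}{2}.$$
The entries of $A_\zeta$ are bounded, so (i) follows.

(ii) Since $A_\zeta$ is complex symmetric, its Hermitian part is $\operatorname{Re}A_\zeta$. The Lax–Milgram lemma gives $u$, holomorphic in $\zeta$, with $\|\nabla_{x,y}u\|\simeq\|\psi\|_{1/2}$. Formula (2) then defines the extension.

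(iii) Differentiating the equation for $u$ in $x$ gives, by induction, $\|\nabla_{x,y}\partial_x^\alpha u\|\lesssim\|\psi\|_{|\alpha|+1/2}$. Taking $x$-derivatives of test functions in (2) proves the claim for $s\in\frac12+\mathbb N$. The other values follow by interpolation. ∎

### 2.2. Shifting the boundary condition

Let $G_0=|D|\tanh(H|D|)$. A potential on the surrogate domain with trace $\varphi$ satisfies $\partial_y^l\Phi|_{y=0}=L_l\varphi$. Here $L_l=|D|^l$ for even $l$, and $L_l=|D|^{l-1}G_0$ for odd $l$. The shifted boundary condition is
$$\sum_{l\ge0}\frac{\zeta^l}{l!}L_l\varphi=\psi .$$
Solving it degree by degree in $\zeta$, and expanding (1) in the same way, gives $\varphi_0=\psi$ and
$$\varphi_j=-\sum_{l=1}^j\frac{\zeta^l}{l!}L_l\varphi_{j-l},\qquad G_j[\zeta]\psi=G_0\varphi_j-\sum_{l=1}^j\nabla\cdot\Big(\frac{\zeta^l}{l!}\nabla L_{l-1}\varphi_{j-l}\Big). \tag{3}$$

**Lemma 2 (Taylor coefficients).** For trigonometric polynomials $\zeta,\psi$, the function $G_j[\zeta]\psi$ is the $j$th Taylor coefficient of $z\mapsto G[z\zeta]\psi$.

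*Proof.* If $\varphi$ is a trigonometric polynomial, its potential is entire in $y$. For small real $z$, formula (1) therefore gives
$$G[z\zeta]\sum_{l\ge0}\frac{(z\zeta)^l}{l!}L_l\varphi=G_0\varphi-\nabla\cdot\sum_{l\ge1}\frac{(z\zeta)^l}{l!}\nabla L_{l-1}\varphi .$$
Both sides are holomorphic in $z$. Comparing powers gives a triangular system of operator identities whose solution is (3). ∎

For general $\zeta$, we let $G_j[\zeta]$ denote this Taylor coefficient.

## 3. The HOS method for slopes less than one

### 3.1. The infinite dimensional problem

With unit gravity, the water wave equations [26] for $U=(\eta,\psi)$ are
$$\eta_t=G[\eta]\psi,\qquad \psi_t=-\eta-\mathcal N(\eta,\psi), \tag{4}$$
the second up to a function of time. Here
$$\mathcal N=\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)B^2,\qquad B=\frac{G[\eta]\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .$$
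The fields $V$ and $B$ are the horizontal and vertical velocities at the surface.

Let $\mathcal K(\eta,\psi)=\frac12(\psi,G[\eta]\psi)$ and $\mathcal J(u,v)=(v,-u)$. The $L^2$ gradient of $\mathcal K$ is $\operatorname{grad}\mathcal K=(\mathcal N,G[\eta]\psi)$. Thus (4) reads $U_t=\mathcal J\operatorname{grad}(\frac12\|\eta\|^2+\mathcal K)$. The Taylor coefficient is $a=1+B_t+V\cdot\nabla B$.

**Assumption 1.** For some $\varepsilon\in(0,1]$, $U$ is a smooth solution of (4) on $[0,T/\varepsilon]$. Its space-time derivatives of order at most $n$ are bounded by $C_n\varepsilon$, for each $n$. Moreover, $|\eta(t)|_*\le\varepsilon r$ with $r<1$, and $a\ge a_0>0$.

All constants may depend on $T,r,a_0$ and the $C_n$. By elliptic regularity, $B$, $V$, $a-1$ and their space-time derivatives are $O(\varepsilon)$. We abbreviate $G=G[\eta(t)]$.

**Remark 1.** For one fixed smooth solution, take $\varepsilon=1$. The sign condition is then automatic [17, 24]. Indeed, the pressure $P$ is superharmonic, vanishes on the surface, and increases downward at the bottom or at great depth. Hopf's lemma gives $a=-\partial_yP>0$ on the surface. For small $\varepsilon$, bounds of the assumed type are those of the large-time existence theory [1]. Multiplying $\varepsilon$ by a constant arranges $r<1$.

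**Lemma 3 (Second variation).** For $E=(e,f)$, put $\omega=f-Be$. Then
$$D^2\mathcal K(U)[E,E]=(\omega,G\omega)+2(e,V\cdot\nabla\omega)+(e,(V\cdot\nabla B)e). \tag{5}$$

*Proof.* When the surface varies by $e$ at fixed $\psi$, the variation of $\Phi$ is harmonic with trace $-Be$. Differentiating (1) gives the formula of Lannes [17],
$$dG[\eta](e)\psi=-G(Be)-\nabla\cdot(Ve).$$
Differentiating $\mathcal N$ then gives $\partial_\eta\mathcal N\,e=BG(Be)+B(\nabla\cdot V)e$. Consequently,
$$D^2\mathcal K(U)[E,E]=(\omega,G\omega)+2(e,V\cdot\nabla f)+(e,B(\nabla\cdot V)e).$$
Insert $f=\omega+Be$ and use $2(e,V\cdot\nabla(Be))=(e^2,V\cdot\nabla B-B\nabla\cdot V)$. ∎

### 3.2. Discrete formulation

For $M\ge2$, set
$$\mathcal K_j(\zeta,\psi)=\tfrac12(\psi,G_j[\zeta]\psi),\qquad \mathcal K^M=\sum_{j<M}\mathcal K_j .$$
The method is the following.

> Find $U_K=(\eta_K,\psi_K)\in\mathcal P_K^2$ such that $U_K(0)=\Pi U(0)$ and
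> $$\partial_tU_K=\Pi\mathcal J\operatorname{grad}\mathcal K^M(U_K)-\big(0,(1+S)\eta_K\big). \tag{6}$$

It keeps the terms of (4) of total degree at most $M$. It is Hamiltonian, with energy $\frac12(\eta,(1+S)\eta)+\mathcal K^M$. We consider two choices of the Fourier multiplier $S$.

**(a) The unmodified method.** Here $S=0$. This is the fully dealiased method of [11, 25].

**(b) Spectral capillarity.** Fix $q>2$ and a smooth radial function $\sigma\ge0$, with $\sigma(k)=0$ for $|k|\le1$ and $\sigma(k)=|k|^q$ for $|k|\ge2$. Set
$$S=\sigma(D/K_0),\qquad K_0=K^{1-2/q}.$$
This term vanishes on wavenumbers up to $K_0$ and has size $K^2$ at the cutoff.

**Assumption 2 (Gap condition).** In case (a), $\varepsilon K^{3/2}\le1$. Nothing is required in case (b).

**Remark 2.** Since the shift $\eta$ has size $\varepsilon$, this is the assumption $|\boldsymbol d|\lesssim h^{1+\zeta}$ of [3] with exponent $\zeta=1/2$.

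**Remark 3.** All products in (6) are exact on a grid with $O(MK)$ points in each direction. One evaluation costs $O(M^2)$ transforms on that grid.

### 3.3. Stability

Let $\Lambda=(1+S)^{1/2}$ and define
$$|||E|||^2=\|\Lambda e\|^2+\|\omega\|_{1/2}^2,\qquad \omega=f-B(t)e .$$
With $\ell=1+d/2$, the inverse inequalities on $\mathcal P_K^2$ are
$$\|E\|\lesssim|||E|||\lesssim K\|E\|,\qquad \|E\|_*\lesssim K^\ell\|E\|. \tag{7}$$

Consider the quadratic form
$$\mathcal Q(t;E)=D^2\mathcal K(U(t))[E,E]+(e,(1+S)e)$$
and its vector field $X(E)=\frac12\mathcal J\operatorname{grad}\mathcal Q=(\dot e,\dot f)$. Write $Y=V\cdot\nabla$, so that $Y^*e=-\nabla\cdot(Ve)$. By (5),
$$\dot e=G\omega+Y^*e,\qquad \dot f=B\dot e-Y\omega-(1+V\cdot\nabla B+S)e. \tag{8}$$
For any functional $\mathcal F(t;E)$, we write $\dot{\mathcal F}=\partial_t\mathcal F+D\mathcal F[X(E)]$. In particular,
$$\dot\omega=-Y\omega-(a+S)e. \tag{9}$$

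Fix a smooth radial function $\chi_0$, equal to $1$ for $|k|\le1/4$ and to $0$ for $|k|\ge1/2$. Put
$$\chi=\chi_0(D/K),\qquad W=Y-\chi Y\chi .$$
The operator $W$ is the high-frequency part of the transport operator. We use the classes $\Psi(\varpi)$ of Appendix A. For $R\in\{Y,W\}$, we have $R\in\varepsilon\Psi(\langle k\rangle)$ and $R+R^*\in\varepsilon\Psi(1)$.

**Lemma 4 (Transport terms).** For $R\in\{Y,W\}$ and smooth $e,\omega$,
$$|(G\omega,R\omega)|\lesssim\varepsilon\|\omega\|_{1/2}^2,\qquad |((a+S)e,R^*e)|\lesssim\varepsilon\|\Lambda e\|^2 .$$

*Proof.* Let $u$ be the transformed potential with trace $\omega$. Take $u'=Ru$ in (2), with $R$ acting in $x$, and write $A=A_\eta$. Then
$$(G\omega,R\omega)=\tfrac12\int\nabla_{x,y}u\cdot(R^*A+AR)\nabla_{x,y}u+\int[\nabla_{x,y},R]u\cdot A\nabla_{x,y}u .$$
The entries of $R^*A+AR=(R^*+R)A+[A,R]$ lie in $\varepsilon\Psi(1)$, uniformly in $y$. The commutator $[\partial_{x_i},R]$ is $R$ with $V$ replaced by $\partial_iV$, so $\|[\nabla_{x,y},R]u\|\lesssim\varepsilon\|\nabla_xu\|$. This proves the first bound.

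For the second, $a+S\in\Psi(\Lambda^2)$ is symmetric, and
$$R(a+S)+(a+S)R^*=[R,a+S]+(a+S)(R+R^*)\in\varepsilon\Psi(\Lambda^2).\qquad∎$$

**Theorem 1 (Stability).** Let Assumptions 1 and 2 hold, and let $K$ be sufficiently large. There is a quadratic form $\mathcal E(t;E)\simeq|||E|||^2$ on $\mathcal P_K^2$ such that every solution in $\mathcal P_K^2$ of
$$E_t=\Pi X(E)+F \tag{10}$$
satisfies
$$\frac{d}{dt}\mathcal E\lesssim\varepsilon\,\mathcal E+\mathcal E^{1/2}|||F|||. \tag{11}$$

*Proof.* Put $Z=(z_1,z_2)=\Pi^\perp X(E)$. Along (10), any quadratic form satisfies
$$\frac d{dt}\mathcal E=\dot{\mathcal E}-D\mathcal E[Z]+D\mathcal E[F]. \tag{12}$$
If $\mathcal E\simeq|||\cdot|||^2$, the last term is $\lesssim\mathcal E^{1/2}|||F|||$. It remains to bound the first two by $\varepsilon|||E|||^2$. All forms below are unchanged when a constant is added to $\omega$, so we give $\omega$ zero mean when estimating.

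*Step 1: the basic energy.* Let
$$\mathcal E_0=(\omega,G\omega)+(e,(a+S)e).$$
By Lemma 1 and $a\ge a_0$, we have $\mathcal E_0\simeq|||E|||^2$. Equations (8) and (9) give
$$\dot{\mathcal E}_0=(\omega,G_t\omega)+(e,a_te)-2(G\omega,Y\omega)+2((a+S)e,Y^*e).$$
Since $|\eta_t|_*\lesssim\varepsilon$, Lemma 1(ii) and Cauchy's estimate bound the first term by $C\varepsilon\|\omega\|_{1/2}^2$. With Lemma 4, we obtain
$$|\dot{\mathcal E}_0|\lesssim\varepsilon|||E|||^2. \tag{13}$$

*Step 2: case (a).* Take $\mathcal E=\mathcal E_0$ and normalize $|||E|||=1$. The gap condition and the inverse inequalities give
$$\|f\|_{1/2}\lesssim1,\qquad \|Be\|_1+\|Y^*e\|\lesssim\varepsilon K,\qquad \|f\|_1+\|\omega\|_1+\|\dot e\|\lesssim K^{1/2}.$$
Schwarz's lemma for $z\mapsto G[z\eta]-G_0$ on $|z|\le1/\varepsilon$, together with Lemma 1, gives $\|(G-G_0)f\|\lesssim\varepsilon\|f\|_1$. Since $\Pi^\perp G_0f=0$ and $\Pi^\perp e=0$, it follows from (8) that
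$$\|\Pi^\perp G\omega\|+\|z_1\|\lesssim\varepsilon K,\qquad \|z_2\|+\|\Pi^\perp(ae-BG\omega)\|\lesssim\varepsilon K^{1/2}.$$
Therefore
$$|D\mathcal E_0[Z]|=2\big|(\Pi^\perp G\omega,z_2)+(\Pi^\perp(ae-BG\omega),z_1)\big|\lesssim\varepsilon^2K^{3/2}\le\varepsilon. \tag{14}$$
This proves (11) in case (a).

*Step 3: the energy in case (b).* Introduce the weight $\mu(k)=K^{-1/2}\Lambda(k)\langle k\rangle^{-1/2}$. For large $K$ and $|k|\ge K/4$,
$$\Lambda^2\ge K^2(|k|/K)^q\gtrsim K|k|,$$
so $\mu\gtrsim1$ there. Hence $1-\chi\in\Psi(\mu)$. From $W=(1-\chi)Y+\chi Y(1-\chi)$ we deduce
$$W,\ W_t,\ [Y,W]\in\varepsilon\Psi(\mu\langle k\rangle). \tag{15}$$
Every operator $R$ in this class satisfies
$$|(e,R\omega)|\lesssim\varepsilon K^{-1/2}\|\Lambda e\|\,\|\omega\|_{1/2}. \tag{16}$$
We define $\mathcal E$ by two expressions, which agree by (5):
$$\mathcal E=\mathcal E_0+2(e,W\omega)=\mathcal Q+(e,B_te)-2(\chi e,Y\chi\omega). \tag{17}$$
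By (16), $\mathcal E\simeq|||E|||^2$ for large $K$.

*Step 4: the term $\dot{\mathcal E}$.* We use the first expression in (17). By (8) and (9), the dot derivative of $(e,W\omega)$ is
$$\big(e,(W_t+[Y,W])\omega\big)+(G\omega,W\omega)-\big((a+S)e,W^*e\big).$$
Now (13), (15), (16) and Lemma 4 give $|\dot{\mathcal E}|\lesssim\varepsilon|||E|||^2$.

*Step 5: the cutoff term.* We use the second expression in (17). Both $\mathcal J$ and $\Pi\mathcal J$ are skew, so $D\mathcal Q[X]=D\mathcal Q[\Pi X]=0$. Thus $D\mathcal Q[Z]=0$.

Since $\dot e$ has zero mean, $z_1$ contains only modes $|k|>K$. Apart from a constant, so does $z_2$. Hence $\chi z_1=0$ and $Y\chi z_2=0$. The variation of $\omega$ in the direction $Z$ is $z_2-Bz_1$, and so
$$D\mathcal E[Z]=2\big((B_t+B\chi Y^*\chi)e,\ z_1\big).$$

Let $\chi_1=\chi_0(D/2K)$. Then $z_1=(1-\chi_1)z_1$ and $1-\chi_1\in\Psi(\mu)$. Moreover $(1-\chi_1)\chi=0$, which gives
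$$(1-\chi_1)B\chi=(1-\chi_1)[B,\chi]\in\varepsilon\Psi(\mu\langle k\rangle^{-1}).$$
It follows that $(1-\chi_1)(B_t+B\chi Y^*\chi)\in\varepsilon\Psi(\mu)$, and therefore
$$\|(1-\chi_1)(B_t+B\chi Y^*\chi)e\|_{1/2}\lesssim\varepsilon K^{-1/2}\|\Lambda e\|.$$
On the other hand,
$$\|z_1\|_{-1/2}\le\|G\omega\|_{-1/2}+\|(1-\chi_1)Y^*e\|_{-1/2}\lesssim\|\omega\|_{1/2}+\varepsilon K^{-1/2}\|\Lambda e\|.$$
Thus $|D\mathcal E[Z]|\lesssim\varepsilon|||E|||^2$, and (12) gives (11). ∎

**Remark 4.** The basic energy $\mathcal E_0$ is adapted to the transport terms, but not to the projection $\Pi$. The Hamiltonian $\mathcal Q$ is adapted to the projection, but its transport term is not controlled by $|||E|||^2$. The form (17) passes from one to the other at wavenumbers where $S$ controls the difference.

### 3.4. Consistency and convergence

Fix $\vartheta\in(r,1)$ and put $c_0=(\vartheta-r)/4$. Norms of multilinear forms are taken with respect to $\|\cdot\|_*$.

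**Lemma 5 (Taylor remainder).** If $\|\tilde U-U(t)\|_*\le c_0\varepsilon$, then
$$\|D^2(\mathcal K-\mathcal K^M)(\tilde U)\|\lesssim(\varepsilon\vartheta)^M,\qquad \|D^2\mathcal K^M(\tilde U)\|+\|D^3\mathcal K^M(\tilde U)\|\lesssim1. \tag{18}$$
Moreover, for each $n$,
$$\|\operatorname{grad}(\mathcal K-\mathcal K^M)(U(t))\|_{H^n}\lesssim\varepsilon(\varepsilon\vartheta)^M. \tag{19}$$

*Proof.* Let $(\zeta,\tilde\psi)$ lie in the complex ball of radius $2c_0\varepsilon$ about $U(t)$, and let $|z|\le1/(\varepsilon\vartheta)$. Then $|z\zeta|_*\le(r+\vartheta)/(2\vartheta)<1$. Lemma 1 gives $|\mathcal K(z\zeta,\tilde\psi)|\lesssim\varepsilon^2$, and Cauchy's estimate in $z$ gives $|\mathcal K_j|\lesssim\varepsilon^2(\varepsilon\vartheta)^j$. On this ball, therefore,
$$|\mathcal K-\mathcal K^M|\lesssim\varepsilon^2(\varepsilon\vartheta)^M,\qquad |\mathcal K^M-\mathcal K_0|\lesssim\varepsilon^3 .$$
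On the ball of half the radius, each derivative costs a factor $C/\varepsilon$. Since $\mathcal K_0$ is a bounded quadratic form, (18) follows.

For (19), the gradient of $(\eta,\psi)\mapsto\mathcal K(z\eta,\psi)$ is
$$\big(z\,\mathcal N(z\eta,\psi),\ G[z\eta]\psi\big).$$
This holds for small real $z$, and then on the whole disc by analyticity. The denominator $1+z^2|\nabla\eta|^2$ in $\mathcal N$ is bounded away from zero, because its quotient by $J$ is a diagonal entry of $A_{z\eta}$ at $y=0$. By Lemma 1(iii), the gradient is $O(\varepsilon)$ in $H^n$ on the disc. Its Taylor coefficients are $\operatorname{grad}\mathcal K_j(U)$, so Cauchy's estimate gives (19). ∎

**Theorem 2 (Convergence).** Let Assumptions 1 and 2 hold. Fix $m\ge1$ and set
$$\nu=4+\tfrac32d,\qquad \delta=K^{-m}+(\varepsilon\vartheta)^M .$$
There are constants $K_*$, $c_*>0$ and $C$, independent of $K$, $M$ and $\varepsilon$, with the following property. If
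$$K\ge K_*\qquad\text{and}\qquad K^\nu\delta\le c_*\varepsilon, \tag{20}$$
then the solution of (6) exists on $[0,T/\varepsilon]$ and satisfies
$$\|\eta-\eta_K\|+\|\psi-\psi_K\|\le C\varepsilon(1+t)\,\delta. \tag{21}$$

*Proof.* The error $E=U_K-\Pi U$ vanishes at $t=0$. It solves (10) with $F=F_1+F_2+F_3$, where
$$\begin{aligned}
F_1&=\Pi\mathcal J\operatorname{grad}(\mathcal K^M-\mathcal K)(U)-(0,S\Pi\eta),\\
F_2&=\Pi\mathcal J\operatorname{Hess}(\mathcal K^M-\mathcal K)(U)E,\\
F_3&=\Pi\mathcal J\big[\operatorname{grad}\mathcal K^M(U_K)-\operatorname{grad}\mathcal K^M(U)-\operatorname{Hess}\mathcal K^M(U)E\big].
\end{aligned}$$
Take $c_*\le1$, and work on the maximal interval on which $U_K$ exists and
$$K^\nu|||E|||\le\varepsilon. \tag{22}$$
Smoothness of $U$ gives $\|\Pi^\perp U\|_*\lesssim\varepsilon K^{-n}$ for every $n$. Together with (7), this shows that $\|E\|_*+\|\Pi^\perp U\|_*\le c_0\varepsilon$ for large $K$. So Lemma 5 applies on the segments joining $U$, $U+E$ and $U_K=U+E-\Pi^\perp U$.

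*Consistency.* The norm $|||\cdot|||$ is bounded by a fixed Sobolev norm, uniformly in $K$. The operator $S$ has fixed order and vanishes for $|k|\le K_0$, where $K_0$ is a positive power of $K$. Hence (19) and the smoothness of $\eta$ give
$$|||F_1|||\lesssim\varepsilon\delta .$$

*Absorption of the Taylor tail.* Test $F_2$ against elements of $\mathcal P_K^2$ and use (7), (18) and (20):
$$|||F_2|||\lesssim K^{1+2\ell}(\varepsilon\vartheta)^M|||E|||\le\varepsilon|||E|||.$$
No information on the sign of the tail is needed.

*Nonlinear terms.* Taylor's formula, (7) and (18) give
$$|||F_3|||\lesssim K^{1+\ell}\big(\|\Pi^\perp U\|_*+\|E\|_*^2\big)\lesssim\varepsilon K^{-m}+K^{1+3\ell}|||E|||^2 .$$
Since $\nu=1+3\ell$, condition (22) bounds the last term by $\varepsilon|||E|||$.

Theorem 1 now yields $\frac d{dt}\mathcal E\lesssim\varepsilon\mathcal E+\varepsilon\delta\,\mathcal E^{1/2}$. By Gronwall's lemma,
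$$|||E(t)|||\le C_1\varepsilon t\delta\qquad\text{for }t\le T/\varepsilon,$$
with $C_1$ independent of $c_*$. If $C_1Tc_*\le1/2$, then (20) improves (22) by a factor of two. The finite dimensional solution therefore continues to $T/\varepsilon$ with (22) in force. Adding $\|\Pi^\perp U\|\lesssim\varepsilon K^{-m}$ proves (21). ∎

**Corollary 1 (Fixed steepness).** Let $U$ be a smooth solution on $[0,T]$ with $\sup_t|\eta(t)|_*<\vartheta<1$, and let $m>\nu$. Use case (b) with
$$M\ge\frac{m\log K}{\log(1/\vartheta)}.$$
Then, for large $K$ and $0\le n\le m$,
$$\sup_{t\le T}\|U-U_K\|_{H^n}\lesssim K^{n-m}.$$

*Proof.* By Remark 1, Assumption 1 holds with $\varepsilon=1$. We have $\delta\le2K^{-m}$, so (20) holds for large $K$. Apply Theorem 2, and use an inverse inequality on $U_K-\Pi U$ for $n>0$. ∎

**Corollary 2 (Fixed order).** Fix $M\ge2$ and $0<\gamma<(M-1)/\nu$. In case (a), require also $\gamma\le2/3$. Let $K=\lfloor\varepsilon^{-\gamma}\rfloor$. Under Assumption 1, for sufficiently small $\varepsilon$,
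$$\|U(t)-U_K(t)\|\lesssim\varepsilon^{M+1}(1+t),\qquad 0\le t\le T/\varepsilon,$$
with a constant that may now depend on $M$ and $\gamma$.

*Proof.* Take $m\ge\max(1,M/\gamma)$. Then $\delta\lesssim\varepsilon^M$ and $K^\nu\delta\lesssim\varepsilon^{M-\gamma\nu}=o(\varepsilon)$. Assumption 2 holds as well, so Theorem 2 applies. ∎

## 4. The HOS method for arbitrary slopes

The restriction $|\eta|_*<1$ serves only to make the Taylor series converge. It can be removed by changing the way the series is summed.

Let $U$ be any smooth solution of (4) on $[0,T]$ with $\min(H+\eta)>0$. The real functions $z\eta(t)$, $0\le z\le1$, are uniformly admissible. The same is then true for complex $z$ in the open neighbourhood
$$\mathcal O=\{z:\operatorname{dist}(z,[0,1])<\rho\}$$
for some $\rho>0$. This radius depends only on bounds for $|\eta|_*$ and $\min(1+\eta/H)$.

Let $g$ be the conformal map of the unit disc onto $\mathcal O$ with $g(0)=0$ and $g'(0)>0$. By symmetry, $g(w_1)=1$ for some $w_1\in(0,1)$. Let $c_{j,M}$ be the value at $w_1$ of the Taylor polynomial of degree $M-1$ of $g(w)^j$. These numbers are real. Define
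$$\mathcal K_g^M=\sum_{j<M}c_{j,M}\,\mathcal K_j .$$
This functional uses the same operators (3) as before.

**Theorem 3 (Convergence for every smooth graph solution).** Let $m>\nu$. Use (6) in case (b), with $\mathcal K^M_g$ in place of $\mathcal K^M$ and with $M\ge m\log K/\log(1/w_1)$. For large $K$, the discrete solution exists on $[0,T]$ and
$$\sup_{t\le T}\|U-U_K\|_{H^n}\lesssim K^{n-m},\qquad 0\le n\le m .$$

*Proof.* Take $\varepsilon=1$. Remark 1 gives $a\ge a_0>0$. In case (b), the proof of Theorem 1 uses the slope bound only through the admissibility of $\eta(t)$. That theorem therefore still holds.

It remains to prove Lemma 5 with $\vartheta=w_1$. Let $(\zeta,\tilde\psi)$ lie in a small complex ball about $U(t)$, of radius independent of $t$. The functions $g(w)\zeta$, $|w|<1$, are then uniformly admissible. Thus
$$w\longmapsto\mathcal K(g(w)\zeta,\tilde\psi)$$
is bounded and holomorphic on the unit disc, and its value at $w_1$ is $\mathcal K(\zeta,\tilde\psi)$.

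Because $g(0)=0$, the Taylor polynomial of degree $M-1$ of this function takes the value $\mathcal K^M_g(\zeta,\tilde\psi)$ at $w_1$. Cauchy's estimate gives $|\mathcal K-\mathcal K^M_g|\lesssim w_1^M$ and $|\mathcal K_g^M|\lesssim1$ on the ball. Hence (18) holds on the ball of half the radius.

The same argument applies to the $H^n$-valued function
$$w\longmapsto\big(g(w)\,\mathcal N(g(w)\eta,\psi),\ G[g(w)\eta]\psi\big)$$
and gives (19). The proofs of Theorem 2 and Corollary 1 use $\mathcal K^M$ only through (18) and (19), so they apply unchanged. ∎

## 5. Summary

We have justified the HOS method at every order. The unmodified method is accurate for weakly nonlinear waves on times of order $1/\varepsilon$. With spectral capillarity, it converges at fixed steepness with a logarithmic number of Taylor terms. With summation weights in addition, it converges for every smooth solution whose surface is a graph.

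The results concern the fully dealiased Hamiltonian scheme, continuous in time and in exact arithmetic. They do not address round-off in the recursion (3), and no numerical experiments are reported. We have not proved that a regularization is necessary at fixed steepness, nor the ill-posedness conjectured in [2]. The exponent $\nu$ is not optimized. In particular, for $M=2$ the theory of [13] allows a finer cutoff than Corollary 2 does.

## References

1. B. Alvarez-Samaniego, D. Lannes, Large time existence for 3D water-waves and asymptotics, *Invent. Math.* 171 (2008).
2. D. M. Ambrose, J. L. Bona, D. P. Nicholls, On ill-posedness of truncated series models for water waves, *Proc. R. Soc. A* 470 (2014).
3. N. M. Atallah, C. Canuto, G. Scovazzi, The second-generation Shifted Boundary Method and its numerical analysis, arXiv:2004.10584 (2020).
4. M. Ruzhansky, V. Turunen, *Pseudo-Differential Operators and Symmetries*, Birkhäuser, 2010.
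5. J. T. Beale, T. Y. Hou, J. Lowengrub, Convergence of a boundary integral method for water waves, *SIAM J. Numer. Anal.* 33 (1996).
6. J. H. Bramble, T. Dupont, V. Thomée, Projection methods for Dirichlet's problem in approximating polygonal domains with boundary-value corrections, *Math. Comp.* 26 (1972).
7. O. P. Bruno, F. Reitich, Approximation of analytic functions: a method of enhanced convergence, *Math. Comp.* 63 (1994).
8. J.-M. Bony, N. Lerner, Quantification asymptotique et microlocalisations d'ordre supérieur I, *Ann. Sci. École Norm. Sup.* 22 (1989).
9. A. Cheng, R. Granero-Belinchón, S. Shkoller, J. Wilkening, Rigorous asymptotic models of water waves, *Water Waves* 1 (2019).
10. R. Coifman, Y. Meyer, Nonlinear harmonic analysis and analytic dependence, *Proc. Sympos. Pure Math.* 43 (1985).
11. W. Craig, C. Sulem, Numerical simulation of gravity waves, *J. Comput. Phys.* 108 (1993).
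12. D. G. Dommermuth, D. K. P. Yue, A high-order spectral method for the study of nonlinear gravity waves, *J. Fluid Mech.* 184 (1987).
13. V. Duchêne, B. Melinand, Rectification of a deep water model for surface gravity waves, *Pure Appl. Anal.* 6 (2024).
14. G. Ducrozet, F. Bonnefoy, D. Le Touzé, P. Ferrant, HOS-ocean: open-source solver for nonlinear waves in open ocean based on high-order spectral method, *Comput. Phys. Commun.* 203 (2016).
15. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
16. T. Y. Hou, P. Zhang, Convergence of a boundary integral method for 3-D water waves, *Discrete Contin. Dyn. Syst. B* 2 (2002).
17. D. Lannes, Well-posedness of the water-waves equations, *J. Amer. Math. Soc.* 18 (2005).
18. A. Main, G. Scovazzi, The shifted boundary method for embedded domain computations. Part I, *J. Comput. Phys.* 372 (2018).
19. D. P. Nicholls, F. Reitich, A new approach to analyticity of Dirichlet–Neumann operators, *Proc. Roy. Soc. Edinburgh A* 131 (2001).
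20. D. P. Nicholls, F. Reitich, Analytic continuation of Dirichlet–Neumann operators, *Numer. Math.* 94 (2003).
21. H. A. Schäffer, Comparison of Dirichlet–Neumann operator expansions for nonlinear surface gravity waves, *Coastal Eng.* 55 (2008).
22. G. Strang, Accurate partial difference methods II. Non-linear problems, *Numer. Math.* 6 (1964).
23. E. Tadmor, Convergence of spectral methods for nonlinear conservation laws, *SIAM J. Numer. Anal.* 26 (1989).
24. S. Wu, Well-posedness in Sobolev spaces of the full water wave problem in 3-D, *J. Amer. Math. Soc.* 12 (1999).
25. B. J. West, K. A. Brueckner, R. S. Janda, D. M. Milder, R. L. Milton, A new numerical method for surface hydrodynamics, *J. Geophys. Res.* 92 (1987).
26. V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, *J. Appl. Mech. Tech. Phys.* 9 (1968).

## Appendix A. Operator estimates

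A *weight* $\varpi$ is a product of real powers of $K$, $\langle k\rangle=(1+|k|^2)^{1/2}$ and $\Lambda(k)$. The function $(1+\sigma)^{1/2}$ is an elliptic symbol of order $q/2$ that is constant near the origin, and $K_0\ge1$. Every weight therefore satisfies, uniformly in $K$ and for some $N$,
$$|\partial_k^\beta\varpi|\lesssim\varpi\,\langle k\rangle^{-|\beta|},\qquad \varpi(k)\lesssim\varpi(k')\,\langle k-k'\rangle^N. \tag{23}$$

The class $\Psi(\varpi)$ consists of the families of operators $b(x,D)$ on $\mathbb T^d$ whose symbols satisfy
$$|\partial_x^\alpha\partial_k^\beta b|\le C_{\alpha\beta}\,\varpi(k)\,\langle k\rangle^{-|\beta|},$$
uniformly in $K$, $\varepsilon$ and $t$. The class $\Psi(1)$ contains $\chi$, $\chi_1$, and multiplication by uniformly smooth functions.

**Theorem A.1 (Symbolic calculus).** If $R_1\in\Psi(\varpi_1)$ and $R_2\in\Psi(\varpi_2)$, then
$$R_1^*\in\Psi(\varpi_1),\qquad R_1R_2\in\Psi(\varpi_1\varpi_2),\qquad [R_1,R_2]\in\Psi(\varpi_1\varpi_2\langle k\rangle^{-1}).$$
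Operators in $\Psi(1)$ are uniformly bounded on $L^2(\mathbb T^d)$. Consequently, for every weight $\varpi$,
$$\|\varpi(D)R_1u\|\lesssim\|(\varpi\varpi_1)(D)u\|.$$

This is the standard calculus for the metric $dx^2+dk^2/\langle k\rangle^2$, applied to symbols that are periodic in $x$; see [15, §§18.5–18.6], [8], and [4] for the torus. Its constants depend on the weights only through (23).
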